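\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qtn}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Min}{\mathfrak{M}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Atypical intersections and moduli of minimal surfaces in flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the continuous families of closed minimal surfaces in a flat torus of any dimension. We prove that the flux is constant in every such family, and that the moduli space of minimal surfaces up to translation is a complex analytic space. Each of its components is obtained by projecting an algebraic family of curves from a fixed abelian variety, and only finitely many components have given genus and bounded area. We also construct a continuous family of immersed minimal surfaces in a flat four-torus which are not complex curves. The proof combines the Ax--Schanuel theorem with the convexity of the Hodge norm on Siegel space.
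\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Schwarz, periodic minimal surfaces have been studied through abelian integrals. The problem of closing up their periods is nevertheless not an algebraic one, nor even a complex analytic one, because only the real parts of the periods are prescribed. The purpose of this paper is to show that its solutions behave as if it were algebraic. Whenever a closed minimal surface moves inside a fixed flat torus, the imaginary parts of its periods stay fixed too, and the motion comes from algebraic geometry.

\subsection{Minimal surfaces in flat tori, after Nagano--Smyth and Meeks}\label{sec:setup}

We first fix the vocabulary, referring to \cite{NS,Me} for background. Let $T=\R^n/\Lambda$ be a flat torus. A \emph{closed minimal surface} of genus $g\geq 2$ in $T$ is a non-constant conformal harmonic map $f:X\to T$ from a compact Riemann surface of genus $g$. Self-intersections and branch points are allowed. Up to translation, $f$ has the Weierstrass representation
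\begin{equation}\label{eq:weier}
f=\re\int(\omega_1,\dots,\omega_n),\qquad \omega_j\in H^0(X,\Omega^1_X),\qquad \omega_1^2+\dots+\omega_n^2=0 .
\end{equation}
The class $a=[\re\omega]\in H^1(X,\Lambda)$ records the homotopy class of $f$. The class $[\im\omega]\in H^1(X,\R^n)$ is the \emph{flux}. Its value on a closed curve is the integral of the unit conormal along that curve.

Let $M$ be the moduli space of curves of genus $g$ with a level three structure, which is a smooth quasi-projective variety. The pairs $(X,a)$ with $X\in M$ and $0\neq a\in H^1(X,\Lambda)$ form a covering space $\mathcal{E}\to M$, and hence a complex manifold. Such a pair determines the holomorphic forms $\omega_j$. The \emph{moduli space of minimal surfaces}
\[
\Min_g(T)\subset\mathcal{E}
\]
is the locus where $\sum\omega_j^2=0$. The $\omega_j$ do not depend holomorphically on $X$, so this is a priori only a real analytic set. There are as many equations as unknowns, so its expected dimension is zero. There are, however, some evident continuous families:
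\begin{itemize}
\item branched covers of a fixed minimal surface, with moving branch points;
\item complex curves moving in an abelian variety;
\item mixtures of the two: if $f_0:X_0\to T_0$ is minimal and $B_0$ is an elliptic curve, then every smooth complex curve in $X_0\times B_0$ maps minimally to $T_0\times B_0$.
\end{itemize}

\begin{qtn}\label{qtn}
What are the continuous families of closed minimal surfaces in a flat torus? Do they all come from complex geometry?
\end{qtn}

For comparison, the Plateau problem does have genuinely real families of solutions: Morgan \cite{Mor} found a smooth curve in $\R^4$ which bounds a continuum of area minimizing surfaces, obtained by rotation. It is also known that periodic minimal surfaces can carry Jacobi fields which are not translations \cite{ES}. So Question \ref{qtn} cannot be answered by the implicit function theorem.

\subsection{Main results}

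Our main theorem answers Question \ref{qtn} for every lattice, genus and codimension.

\begin{thm}\label{thm:main}
Let $T$ be a flat torus and let $g\geq 2$.
\begin{enumerate}
\item The flux is locally constant on $\Min_g(T)$, and $\Min_g(T)$ is a complex analytic subset of $\mathcal{E}$.
\item Let $\mathcal{W}$ be an irreducible component of $\Min_g(T)$. There are an abelian variety $B$, a homomorphism of real tori $p:B\to T$, an irreducible algebraic variety $S$ finite over $M$, and an algebraic family of homomorphisms $\varphi_s:\Jac(X_s)\to B$, such that $\mathcal{W}$ consists exactly of the maps
\[
X_s\hookrightarrow\Jac(X_s)\xrightarrow{\ \varphi_s\ }B\xrightarrow{\ p\ }T,\qquad s\in S .
\]
\item The area is constant on each irreducible component. For every $A>0$, only finitely many components have area at most $A$.
\end{enumerate}
\end{thm}

The torus $T$ need not carry a complex structure, and may have odd dimension. Even so, every component of $\Min_g(T)$ has even real dimension, so none is an arc or a circle. Part 3 implies that the areas of the genus $g$ minimal surfaces in $T$ form a closed discrete subset of $\R$. Part 2 gives the following rigidity criterion.

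\begin{cor}\label{cor:rigid}
A closed minimal surface $f:X\to T$ fails to be isolated in $\Min_g(T)$ if and only if $X$ is a fibre of a non-isotrivial fibration of a smooth projective surface $\mathcal{X}$, and $f$ extends to a pluriharmonic map $\mathcal{X}\to T$ which is conformal on the fibres.

In particular, $f$ is isolated if $\Jac(X)$ is simple. It is also isolated if every non-zero class in the kernel of $H_1(X,\Z)\to H_1(T,\Z)$ has non-zero flux.
\end{cor}

One might guess that the families listed in \S\ref{sec:setup} are the only ones. In dimension four, this would mean that an immersed minimal surface which moves is a complex curve, as Micallef \cite{Mi} proved for stable ones. This guess is false.

\begin{thm}\label{thm:example}
There is a flat four-torus containing a family of immersed minimal surfaces of genus $9$, depending on one complex parameter and of non-constant conformal type, none of which is holomorphic for any translation invariant complex structure.
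\end{thm}

\begin{rem}
Theorem \ref{thm:main} turns the existence of a family into a question about algebraic curves in abelian varieties, but it does not list the families. In particular, we do not decide whether a flat three-torus can contain a family of possibly self-intersecting minimal surfaces other than branched covers.
\end{rem}

\subsection{The strategy}

Minimal surfaces are the critical points of an energy function on Teichm\"uller space. This function is the restriction of a convex function on Siegel space. Convexity says nothing by itself, since the Torelli locus is not totally geodesic. The point is that a positive dimensional critical locus is an \emph{atypical intersection}, and this supplies the missing totally geodesic subspace. We proceed as follows.
\begin{enumerate}
\item[I.] Complexify, so that the energy becomes a rational function of the periods of a variation of Hodge structure on $M\times\overline{M}$.
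\item[II.] Use Ax--Schanuel to show that, along a family of critical points, the energy is also critical in the directions given by the monodromy group of the Zariski closure of the family.
\item[III.] Apply convexity on the orbit of this group, and deduce that the flux is constant.
\item[IV.] Repeat the argument on a whole component, and use the rationality of $a$ to produce the abelian variety $B$.
\end{enumerate}

\subsection{Related works}

The link between minimal surfaces in tori and Jacobians goes back to Nagano and Smyth \cite{NS}. Moduli of periodic minimal surfaces were studied by Meeks \cite{Me}, Pirola \cite{Pi}, Arezzo and Pirola \cite{AP}, and Ejiri \cite{Ej}, who also regards the energy as a function of the period matrix. The deformation results of these papers mostly let the lattice vary, and apply at non-degenerate surfaces or in low genus. Stability is studied in \cite{Mi,AM}. We are not aware of an earlier description of the positive dimensional components in a fixed torus of arbitrary dimension.

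Step II rests on the Ax--Schanuel theorem for principal bundles of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. We apply it in the period torsor, as do Bakker and Tsimerman \cite{BT} and Baldi and Urbanik \cite{BU}, and we use the construction of that torsor given in \cite{BU}. The computation with stabilizers in Step IV is the standard one for minimal vectors, from Kempf--Ness \cite{KN} and Richardson--Slodowy \cite{RS}.

\subsection{Outline of paper}

In \S\ref{sec:recap} we recall what we need about the energy and about monodromy. Steps I and II are carried out in \S\ref{sec:atyp}, and Step III in \S\ref{sec:flux}. In \S\ref{sec:alg} we finish the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:rigid}. Theorem \ref{thm:example} is proved in \S\ref{sec:example}, which is independent of the rest.

\section{Recap on energy and periods}\label{sec:recap}

\subsection{The energy on Siegel space}

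Fix a closed oriented surface $\Sigma$ of genus $g$. Let $V=H^1(\Sigma,\R)$, with its cup product $Q$. Let $\check D$ be the Grassmannian of Lagrangian subspaces of $V_\C$. Siegel space $D\subset\check D$ consists of those $F$ on which $iQ(v,\bar v)$ is positive definite. For $F\in D$, let $J_F$ be the real operator equal to $-i$ on $F$ and to $i$ on $\overline F$. Then
\[
\langle u,v\rangle_F=Q(u,J_Fv)
\]
is a scalar product on $V$. The adjoint of $\xi\in\mathfrak{sp}(V)$ is $\xi^*=-J_F^{-1}\xi J_F$.

Teichm\"uller space $\Teich$ is the universal cover of $M$. We write $x\mapsto F_x=H^{1,0}(X_x)$ for the period map $\Teich\to D$. The operator $J_x=J_{F_x}$ is the Hodge star. The holomorphic form with real part $v\in V$ has class $v+iJ_xv$.

Given $a=(a_1,\dots,a_n)\in V^n$, set
\[
E(F)=\sum_j\|a_j\|_F^2 .
\]
Let $\Crit(a)\subset\Teich$ be the critical locus of $x\mapsto E(F_x)$. The differential of this function is a non-zero constant multiple of the Hopf differential $\sum\omega_j^2$ (see \cite{SU,Ej}). So, for $0\neq a\in H^1(\Sigma,\Lambda)$, the set $\Crit(a)$ is the preimage of $\Min_g(T)$ under the map $\Teich\to\mathcal{E}$, $x\mapsto(X_x,a)$, which covers a component of $\mathcal{E}$. The minimal surface at $x$ has area $\frac12E(F_x)$ and flux $J_xa$.

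For $\xi\in\mathfrak{sp}(V)$ and $F_t=e^{t\xi}F$ we have $J_{F_t}=e^{t\xi}J_Fe^{-t\xi}$, and therefore
\begin{equation}\label{eq:orbit}
E(F_t)=\sum_j\|e^{-t\xi}a_j\|_F^2 .
\end{equation}
Two points of $D$ are joined by a unique geodesic. The geodesics through $F$ are the curves $F_t$ for which $\xi$ is self-adjoint, that is, anticommutes with $J_F$.

\begin{lem}\label{lem:convex}
Let $F_t=e^{t\xi}F$, with $\xi$ self-adjoint. Suppose that $t\mapsto E(F_t)$ is critical at $t=0$ and at $t=1$. Then $\xi a_j=0$ and $J_{F_1}a_j=J_Fa_j$ for all $j$.
\end{lem}

\begin{proof}
By \eqref{eq:orbit}, the second derivative of $E(F_t)$ is $4\sum_j\|e^{-t\xi}\xi a_j\|_F^2$. Its integral over $[0,1]$ is zero, so $\xi a_j=0$. Hence $\xi J_Fa_j=-J_F\xi a_j=0$, and $J_{F_1}a_j=e^{\xi}J_Fe^{-\xi}a_j=J_Fa_j$.
\end{proof}

\subsection{Monodromy}

The \emph{algebraic monodromy group} of a local system is the identity component of the Zariski closure of its monodromy group. We use the following consequence of the theorem of the fixed part. See \cite[\S4.2]{De}, \cite[Thm.~1]{An} and \cite[\S\S3--4]{Mo}.

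\begin{thm}[Deligne, Andr\'e]\label{thm:mono}
Consider a polarized integral variation of Hodge structure of type $\{(1,0),(0,1)\}$ on a smooth connected quasi-projective variety $Y$. Let $N$ be its algebraic monodromy group, and let $F$ be the period of a point of the universal cover $\widetilde Y$. Then $N$ is a semisimple $\Q$-group normalized by $J_F$. The orbit $D_N=N(\R)^+\cdot F$ is a closed, complex, totally geodesic submanifold of Siegel space, and it contains the image of $\widetilde Y$.
\end{thm}

\section{Critical points as atypical intersections}\label{sec:atyp}

In this section and the next, $a\in V^n$ is arbitrary. Its periods need not lie in a lattice.

\subsection{Complexifying the energy}

The conjugate variety $\overline M$ carries the conjugate family of curves. Its variation of Hodge structure has the same local system as that of $M$, is polarized by $-Q$, and has period map $x\mapsto\overline{F_x}$. On $M\times\overline M$ we thus have a variation with fibre $V\oplus V$ and holomorphic period map
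\[
\Phi:\Teich\times\overline{\Teich}\to D\times\overline D\subset\check D\times\check D,\qquad (x,x')\mapsto(F_x,\overline{F_{x'}}).
\]
Here $\overline D=\{\overline F:F\in D\}$.

If $(F,F')\in D\times\overline D$, then $F\cap F'=0$, because $iQ(v,\bar v)$ has opposite signs on the two spaces. Let $J_{F,F'}$ be equal to $-i$ on $F$ and to $i$ on $F'$, and put
\[
E_\C(F,F')=\sum_jQ(a_j,J_{F,F'}a_j).
\]
This is a rational function on $\check D\times\check D$. It is regular on $D\times\overline D$, and $E_\C(F,\overline F)=E(F)$. The diagonal of $\Teich\times\overline{\Teich}$ is totally real of half dimension. Therefore
\begin{equation}\label{eq:diag}
x\in\Crit(a)\iff (x,x)\text{ is a critical point of }E_\C\circ\Phi .
\end{equation}

\subsection{Ax--Schanuel after Bl\'azquez-Sanz, Casale, Freitag and Nagloo}\label{sec:AS}

Let $U$ be a connected complex manifold, and let $\iota:U\to\Teich\times\overline{\Teich}$ be holomorphic. Let $Y$ be the Zariski closure of its image in $M\times\overline M$, which is irreducible. Choose a non-empty, connected and simply connected open set $U_0\subset U$ which maps to the smooth locus $Y^{\mathrm{sm}}$. Over $U_0$, the map $\iota$ identifies the local system with $V\oplus V$. The algebraic monodromy group of $Y^{\mathrm{sm}}$ thus becomes a subgroup $N\subset\Sp(V)\times\Sp(V)$. We write $\mathfrak n$ for its complex Lie algebra.

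Pass to a connected finite \'etale cover $Y'\to Y^{\mathrm{sm}}$ whose monodromy lies in $N$, and lift $U_0$ to $Y'$. By a \emph{frame} at $y\in Y'$ we mean an isomorphism from the fibre of the flat bundle at $y$ to $V_\C\oplus V_\C$. Let $P\to Y'$ consist of the $N(\C)$-translates of the analytic continuations of the flat frame given over $U_0$. Since the Gauss--Manin connection has regular singularities, $P$ is an algebraic $N$-torsor with an algebraic flat connection \cite[\S\S2.2--2.3]{BU}. Each leaf meets each fibre in a monodromy orbit, so every leaf is Zariski dense in $P$.

A local flat frame gives coordinates $(y,h)$ on $P$, with $h\in N(\C)$. In these coordinates the leaves are the level sets of $h$, and the connection form is $\theta=dh\,h^{-1}$. It is an algebraic $\mathfrak n$-valued one-form, and $d\theta=\theta\wedge\theta$. Applying a frame to the Hodge filtration defines an algebraic map $\nu:P\to\check D\times\check D$. In the coordinates given by the frame over $U_0$,
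\begin{equation}\label{eq:nu}
\nu(y,h)=h\cdot\Phi(y),
\end{equation}
and $U_0$ maps to the leaf $h=1$. Let $Z\subset P$ be the Zariski closure of the image of $U_0$. It is irreducible and dominates $Y'$.

The next lemma is a form of the main theorem of \cite{BCFN}. We include the proof, which follows theirs.

\begin{lem}\label{lem:AS}
There is a dense Zariski open subset $Z^\circ$ of the smooth locus of $Z$ on which $\theta:T_zZ\to\mathfrak n$ is surjective.
\end{lem}

\begin{proof}
Let $Z^\circ$ be the set of smooth points where $\theta|_{TZ}$ has maximal rank. Put $\mathfrak l_z=\theta(T_zZ)$. This defines an algebraic map from $Z^\circ$ to a Grassmannian. By the constant rank theorem applied to $h|_{Z^\circ}$, the space $\mathfrak l_z$ depends locally only on $h(z)$. So it is locally constant on the preimage of $Z^\circ$ in $U_0$. This preimage is connected, being the complement of a proper analytic subset, and its image is Zariski dense in $Z$. Hence $\mathfrak l_z=\mathfrak l$ is constant on $Z^\circ$. The equation $d\theta=\theta\wedge\theta$ shows that $\mathfrak l$ is a Lie subalgebra.

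Suppose that $\mathfrak l\neq\mathfrak n$. Let $L\subset N_\C$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak l$. By a theorem of Chevalley, the derived algebra of $\operatorname{Lie}L$ is $[\mathfrak l,\mathfrak l]$. As $\mathfrak n$ is semisimple, $\dim L<\dim N$.

The coset $Lh$ is locally constant on $Z^\circ$. So the action map $L\times Z^\circ\to P$ has rank at most $\dim Y'+\dim L<\dim P$, and its image is not Zariski dense. On the other hand, $Z^\circ\to Y'$ is a submersion at a general point, so this image contains an open piece of a leaf. This contradicts the Zariski density of the leaves.
\end{proof}

\subsection{Criticality along the monodromy orbit}

We keep the notation of \S\ref{sec:AS}. Let $D_N\subset D\times\overline D$ be the orbit given by Theorem \ref{thm:mono}.

\begin{prop}\label{prop:key}
Suppose that every point of $\iota(U)$ is a critical point of $E_\C\circ\Phi$. Then, for every $u\in U$, the point $\Phi(\iota(u))$ lies in $D_N$ and is a critical point of $E_\C|_{D_N}$.
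\end{prop}

\begin{proof}
By Theorem \ref{thm:mono}, the map $\Phi\circ\iota$ sends $U_0$ into $D_N$. Since $D_N$ is a closed complex submanifold and $U$ is connected, the same holds for $U$.

The function $E_\C\circ\Phi\circ\iota$ has zero differential, so it is constant. The rational function $E_\C\circ\nu$ is therefore constant on the image of $U_0$, and hence on $Z$. Let $z=(y,1)\in Z^\circ$ be the image of a point $u\in U_0$, and let $v\in T_zZ$ project to $v_Y\in T_yY'$. Differentiating \eqref{eq:nu} gives
\[
0=d(E_\C\circ\nu)(v)=d(E_\C\circ\Phi)(v_Y)+dE_\C\bigl(\theta(v)\cdot\Phi(y)\bigr).
\]
The first term on the right vanishes by hypothesis. By Lemma \ref{lem:AS},
\[
dE_\C\bigl(\xi\cdot\Phi(\iota(u))\bigr)=0\qquad\text{for all }\xi\in\mathfrak n .
\]
For fixed $\xi$, this is a holomorphic identity in $u$ which holds on a non-empty open set. So it holds on all of $U$. The vectors $\xi\cdot\Phi(\iota(u))$ span the tangent space of $D_N$.
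\end{proof}

\section{Rigidity of the flux}\label{sec:flux}

The following statement contains part 1 of Theorem \ref{thm:main}.

\begin{thm}\label{thm:flux}
For every $a\in V^n$, the map $x\mapsto J_xa$ is locally constant on $\Crit(a)$, and $\Crit(a)$ is a complex analytic subset of $\Teich$.
\end{thm}

\begin{proof}
Let $\gamma$ be a real analytic arc in $\Crit(a)$. After shortening it, the map $s\mapsto(\gamma(s),\gamma(s))$ extends to a holomorphic map $\iota$ from a disc $U$ to $\Teich\times\overline{\Teich}$. By \eqref{eq:diag} and the identity theorem, $\iota$ satisfies the hypothesis of Proposition \ref{prop:key}.

Take two points of the arc, and let $F_t$, $0\leq t\leq1$, be the geodesic joining their periods. Then $(F_t,\overline{F_t})$ is a geodesic of $D\times\overline D$ whose endpoints lie in $D_N$. Since $D_N$ is complete, connected and totally geodesic, it contains this geodesic. By Proposition \ref{prop:key}, the function $E(F_t)=E_\C(F_t,\overline{F_t})$ is critical at both endpoints. Lemma \ref{lem:convex} now shows that $J_xa$ is constant along $\gamma$.

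The real analytic set $\Crit(a)$ has a locally finite stratification by connected real analytic submanifolds. We have shown that the continuous map $x\mapsto J_xa$ is constant on each stratum. It is therefore locally constant.

Finally, fix $x_0\in\Crit(a)$ and put $c_j=a_j+iJ_{x_0}a_j$. If $c_j\in F_x$, then $c_j$ is the class of the holomorphic form on $X_x$ with real part $a_j$. So, near $x_0$,
\[
\Crit(a)=\Bigl\{x:\ c_1,\dots,c_n\in F_x\ \text{ and }\ \sum_jc_j^2=0\text{ in }H^0\bigl(X_x,(\Omega^1)^{\otimes2}\bigr)\Bigr\}.
\]
These conditions are holomorphic in $x$.
\end{proof}

\section{Algebraicity and finiteness}\label{sec:alg}

From now on $0\neq a\in H^1(\Sigma,\Lambda)$. The span of the $a_j$ is then a rational subspace of $V$.

\subsection{The fixed abelian variety}

\begin{prop}\label{prop:fixed}
Let $W$ be an irreducible component of $\Crit(a)$. There is a rational subspace $K\subset V$, containing the $a_j$, such that $J_xK=K$ for all $x\in W$ and $J_x|_K$ does not depend on $x\in W$.
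\end{prop}

\begin{proof}
Let $W^\circ$ be the smooth locus of $W$, which is connected. Let $Y_1$ be the Zariski closure of its image in $M$. Choose a ball $O\subset W^\circ$ which maps to $Y_1^{\mathrm{sm}}$. Let $H\subset\Sp(V)$ be the corresponding algebraic monodromy group, with real Lie algebra $\mathfrak h$.

We apply \S\ref{sec:atyp} to $U=W^\circ\times\overline{W^\circ}$ and $U_0=O\times\overline O$, where bars denote conjugate complex structures. Here $Y=Y_1\times\overline{Y_1}$ and $N=H\times H$. By \eqref{eq:diag}, the differential of $E_\C\circ\Phi$ vanishes at the points of the diagonal of $U$. By the identity theorem it vanishes at all points of $U$. Proposition \ref{prop:key}, applied on the diagonal, shows that for every $x\in W^\circ$ the period $F_x$ lies in $D_H$ and is a critical point of $E|_{D_H}$.

Fix $x_0\in O$, and use the scalar product at $x_0$. By \eqref{eq:orbit}, criticality means that
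\begin{equation}\label{eq:moment}
\sum_j\langle\xi a_j,a_j\rangle=0\qquad\text{for all }\xi\in\mathfrak h .
\end{equation}
Define
\[
\mathfrak h_a=\{\xi\in\mathfrak h:\xi a_j=0\text{ for all }j\},\qquad K=\{v\in V:\mathfrak h_av=0\}.
\]
Both $\mathfrak h$ and the span of the $a_j$ are rational, so $\mathfrak h_a$ and $K$ are rational. Clearly $a_j\in K$.

Since $J_{x_0}$ normalizes $H$, the algebra $\mathfrak h$ is stable under adjoints. Applying \eqref{eq:moment} to $[\xi,\xi^*]$ gives
\[
\sum_j\|\xi^*a_j\|^2=\sum_j\|\xi a_j\|^2 .
\]
So $\mathfrak h_a$ is also stable under adjoints. This says that $J_{x_0}$ normalizes $\mathfrak h_a$, and hence $J_{x_0}K=K$.

Now let $x\in W^\circ$. Write $F_x=e^\xi F_{x_0}$ with $\xi\in\mathfrak h$ self-adjoint. Both periods are critical for $E|_{D_H}$, so $\xi\in\mathfrak h_a$ by Lemma \ref{lem:convex}. Thus $e^\xi$ is the identity on $K$, and $J_x=e^\xi J_{x_0}e^{-\xi}$ agrees with $J_{x_0}$ on $K$. By continuity this holds for all $x\in W$.
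\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:main}]
The component $\mathcal{W}$ is the image of an irreducible component $W$ of some $\Crit(a)$. Take $K$ as in Proposition \ref{prop:fixed}. The lattice $K_\Z=K\cap H^1(\Sigma,\Z)$ carries a polarized Hodge structure which is independent of $x\in W$. So $K_\Z=H^1(B,\Z)$ for a fixed abelian variety $B$.

The class $a\in K_\Z\otimes\Lambda$ defines a homomorphism of real tori $p:B\to T$. Let $\eta_j$ be the holomorphic one-form on $B$ with real part $a_j$, and put $q=\sum\eta_j^2$. For any curve $X$ and any homomorphism $\varphi:\Jac(X)\to B$, the composite map $X\to T$ is harmonic. It is conformal exactly when $q$ pulls back to zero on $X$.

Homomorphisms from the universal Jacobian to $B$ are parametrized by a scheme $\mathcal{H}$, which is a disjoint union of schemes finite and unramified over $M$. The vanishing of the pullback of $q$ is a Zariski closed condition, and defines a subset $\mathcal{H}_0\subset\mathcal{H}$. For $x\in W$, the inclusion $K_\Z\subset H^1(X_x,\Z)$ is a morphism of Hodge structures. This gives a holomorphic map $W\to\mathcal{H}_0$. Let $S$ be an irreducible component of $\mathcal{H}_0$ containing its image.

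The map $(X,\varphi)\mapsto(X,\varphi^*a)$ sends $S$ holomorphically to $\Min_g(T)$. Its image contains $\mathcal{W}$. As $S$ is irreducible, this image lies in a single irreducible component of $\Min_g(T)$. So it equals $\mathcal{W}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Suppose that $f$ is not isolated. Then it lies on a component $\mathcal{W}$ of positive dimension. Choose an irreducible curve in $S$ through a point representing $f$. After normalizing and making a finite base change, the family of curves $X_s$ over it has a section. The $\varphi_s$ then define a morphism from the total space to $B$. This morphism extends to a smooth projective model $\mathcal{X}$, because $B$ is an abelian variety. Composing with $p$ and a translation gives the required pluriharmonic map. The fibration is not isotrivial, since $S$ is finite over $M$. Conversely, the nearby fibres of such a fibration give a non-constant family in $\Min_g(T)$.

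If $\dim W>0$, then $K\neq V$, because the period map $\Teich\to D$ has discrete fibres. Also $K\neq0$. So $\Jac(X)$ is not simple. Moreover some non-zero class in $H_1(X,\Z)$ is annihilated by $K$. Since $K$ contains the $a_j$ and the $J_xa_j$, this class has zero image in $H_1(T,\Z)$ and zero flux.
\end{proof}

\subsection{Finiteness of the components of bounded area}

\begin{proof}[Proof of part 3 of Theorem \ref{thm:main}]
The area is $\frac12\sum Q(a_j,J_xa_j)$, which is locally constant by Theorem \ref{thm:flux}.

Suppose that infinitely many irreducible components have area at most $A$. On the $k$-th one, choose a point $(X_k,a^{(k)})$ which lies on no other component. After passing to a subsequence, $X_k$ converges to a stable curve in the Deligne--Mumford compactification. We use plumbing coordinates near this curve, so that its nodes, if there are any, are smoothed as $z_rw_r=t_r$ with $|z_r|,|w_r|<1$.

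Passing to a further subsequence, we may suppose that all the $X_k$ lie in one sector $\Delta$ of a small polydisc. By this we mean that each $t_r$ is non-zero and $\arg t_r$ lies in a fixed interval of length less than $2\pi$. The family over $\Delta$ is topologically trivial, so we may regard the $a^{(k)}$ as elements of $H^1(\Sigma,\Lambda)$. We may also suppose that the level structures agree.

\emph{The classes $a^{(k)}$ are bounded.} Let $\omega=(\omega_1,\dots,\omega_n)$ be the Weierstrass form on $X_k$. Its $L^2$ norm is bounded in terms of $A$. By the Cauchy estimates, $\omega$ is uniformly bounded outside the necks $2|t_r|<|z_r|<\frac12$.

On one neck, dropping the index $r$, write
\[
\omega=\Bigl(c_0+\sum_{m\geq1}c_mz^m+\sum_{m\geq1}d_mw^m\Bigr)\frac{dz}{z},\qquad c_m,d_m\in\C^n .
\]
These terms are orthogonal on $|t|<|z|<1$. So there is a constant $C$, independent of $k$, with
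\[
|c_m|,\,|d_m|\leq C\sqrt m\quad(m\geq1),\qquad |c_0|^2\log(1/|t|)\leq C .
\]
In particular $c_0\to0$. The real period $\re(2\pi ic_0)$ lies in $\Lambda$, so it vanishes for large $k$. Thus $c_0$ is real. The constant term of the equation $\sum\omega_j^2=0$ now gives
\[
|c_0|^2=c_0\cdot c_0=-2\sum_{m\geq1}(c_m\cdot d_m)\,t^m=O(|t|).
\]
Hence $|c_0|\log(1/|t|)\to0$, and the integral of $\omega$ along a radial segment crossing the neck is bounded.

Since the arguments of the $t_r$ are bounded on $\Delta$, a fixed basis of $H_1(\Sigma,\Z)$ can be represented on each $X_k$ by a bounded number of such radial segments, together with arcs of bounded length outside the necks. So the periods of $\omega$ are bounded, as claimed.

\emph{Conclusion.} As $\Lambda$ is discrete, we may suppose that $a^{(k)}=a$ for all $k$. In a suitable symplectic basis, the period matrix on $\Delta$ has the form
\[
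\sum_r\frac{\log t_r}{2\pi i}\,N_r+\Psi,
\]
where the $N_r$ are constant matrices and $\Psi$ is holomorphic on the whole polydisc \cite{Sc}. After shrinking the polydisc, the energy on $\Delta$ and its critical locus are therefore definable in $\R_{\mathrm{an},\exp}$.

By \cite{DM}, a set definable in this structure is a finite union of connected real analytic submanifolds. By the Baire category theorem and the identity theorem, each of these submanifolds maps into a single irreducible component of $\Min_g(T)$. So two of the points $(X_k,a)$ lie on a common component. This contradicts their choice.
\end{proof}

\section{Example: a non-holomorphic family in a four-torus}\label{sec:example}

We prove Theorem \ref{thm:example}. The idea is to combine the horizontal coordinates of the conjugate P and D surfaces of Schwarz in such a way that their Hopf differentials cancel.

\subsection{The torus}

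Let $C$ be the genus three curve $y^2=x^8-14x^4+1$, and put
\[
\alpha_1=(1-x^2)\frac{dx}{y},\qquad \alpha_2=i(1+x^2)\frac{dx}{y}.
\]
These holomorphic forms have no common zero. They span the $(-1)$-eigenspace of the involution $\sigma(x,y)=(-x,y)$ on $H^0(C,\Omega^1)$. The quotient $\pi:C\to C'=C/\sigma$ is the elliptic curve $y^2=u^4-14u^2+1$, where $u=x^2$. We fix an origin on $C'$. The map $\pi$ is branched over a set $R$ of four points, and
\begin{equation}\label{eq:hopf}
\alpha_1^2+\alpha_2^2=-\frac{4x^2\,dx^2}{y^2}=-\pi^*\Bigl(\frac{du}{y}\Bigr)^2 .
\end{equation}

The antiholomorphic involution $\tau(x,y)=(-1/\bar x,\ \bar y/\bar x^4)$ commutes with $\sigma$, and substitution gives $\tau^*\alpha_j=-\overline{\alpha_j}$. Hence $\re\alpha_1,\re\alpha_2$ form a basis of the subspace of $H^1(C,\R)$ on which $\sigma=-1$ and $\tau=-1$. Likewise $\im\alpha_1,\im\alpha_2$ form a basis of the subspace on which $\sigma=-1$ and $\tau=1$. Both subspaces are rational. So the periods of $\re(\alpha_1,\alpha_2)$ and of $\im(\alpha_1,\alpha_2)$ form lattices $\Lambda_1$ and $\Lambda_2$ in $\R^2$. We take
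\[
T=\R^2/\Lambda_1\times\R^2/\Lambda_2 .
\]

\subsection{Proof of Theorem \ref{thm:example}}

For $t\in C'$, let
\[
X_t=\{(p_1,p_2)\in C\times C:\ \pi(p_1)=\pi(p_2)+t\}.
\]
For all but finitely many $t$, the sets $R$ and $R+t$ are disjoint. Then $X_t$ is a smooth connected $(\Z/2)^2$-cover of $C'$, branched over eight points. By Riemann--Hurwitz it has genus $9$.

On $X_t$ consider the forms
\[
(\omega_1,\omega_2,\omega_3,\omega_4)=\bigl(\mathrm{pr}_1^*\alpha_1,\ \mathrm{pr}_1^*\alpha_2,\ -i\,\mathrm{pr}_2^*\alpha_1,\ -i\,\mathrm{pr}_2^*\alpha_2\bigr).
\]
Their real periods lie in $\Lambda_1\times\Lambda_2$. The form $du/y$ is translation invariant, so its two pullbacks to $X_t$ agree. By \eqref{eq:hopf}, $\sum\omega_j^2=0$. At each point of $X_t$ one of the two projections is unramified, so the $\omega_j$ have no common zero. Thus \eqref{eq:weier} defines a minimal immersion $f_t:X_t\to T$.

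The group $(\Z/2)^2$ acts on the pairs $(\omega_1,\omega_2)$ and $(\omega_3,\omega_4)$ by different characters. So the four forms are linearly independent over $\C$. If $f_t$ were holomorphic for a translation invariant complex structure on $T$, they would span a space of dimension at most two.

Finally, the fibre $X_0$ is the union of the diagonal and the graph of $\sigma$. These are two copies of $C$ which meet transversally at the four fixed points of $\sigma$. So $X_0$ is a singular stable curve, and the conformal type of $X_t$ is not constant. \qed

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. \emph{Compositio Math.} 82 (1992).

\bibitem{AM} C.~Arezzo and M.~Micallef. Minimal surfaces in flat tori. \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{AP} C.~Arezzo and G.~P.~Pirola. On the existence of periodic minimal surfaces. \emph{J. Algebraic Geom.} 8 (1999).

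\bibitem{BT} B.~Bakker and J.~Tsimerman. Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture. arXiv:2208.05182.

\bibitem{BU} G.~Baldi and D.~Urbanik. Effective atypical intersections and applications to orbit closures. arXiv preprint (2024).

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo. A differential approach to Ax--Schanuel, I. arXiv:2102.03384.

\bibitem{De} P.~Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{DM} L.~van den Dries and C.~Miller. On the real exponential field with restricted analytic functions. \emph{Israel J. Math.} 85 (1994).

\bibitem{Ej} N.~Ejiri. A differential-geometric Schottky problem, and minimal surfaces in tori. \emph{Contemp. Math.} 308 (2002).

\bibitem{ES} N.~Ejiri and T.~Shoda. The Morse index of a triply periodic minimal surface. \emph{Differential Geom. Appl.} 58 (2018).

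\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer (1979).

\bibitem{Me} W.~H.~Meeks III. The theory of triply periodic minimal surfaces. \emph{Indiana Univ. Math. J.} 39 (1990).

\bibitem{Mi} M.~Micallef. Stable minimal surfaces in flat tori. \emph{Contemp. Math.} 49 (1986).

\bibitem{Mo} B.~Moonen. Linearity properties of Shimura varieties, I. \emph{J. Algebraic Geom.} 7 (1998).

\bibitem{Mor} F.~Morgan. A smooth curve in $\R^4$ bounding a continuum of area minimizing surfaces. \emph{Duke Math. J.} 43 (1976).

\bibitem{NS} T.~Nagano and B.~Smyth. Minimal varieties and harmonic maps in tori. \emph{Comment. Math. Helv.} 50 (1975).

\bibitem{Pi} G.~P.~Pirola. The infinitesimal variation of the spin abelian differentials and periodic minimal surfaces. \emph{Comm. Anal. Geom.} 6 (1998).

\bibitem{RS} R.~W.~Richardson and P.~J.~Slodowy. Minimum vectors for real reductive algebraic groups. \emph{J. London Math. Soc.} 42 (1990).

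\bibitem{SU} J.~Sacks and K.~Uhlenbeck. Minimal immersions of closed Riemann surfaces. \emph{Trans. Amer. Math. Soc.} 271 (1982).

\bibitem{Sc} W.~Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Invent. Math.} 22 (1973).

\end{thebibliography}

\end{document}
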